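\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\A{\mathbb A}
\def\cO{\mathcal O}
\def\Kbar{\overline{K}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Cl}{Cl}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}
\title[Pro-$p$ descent and points of bounded height]{Pro-$p$ descent and integral points of bounded height on varieties with large fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
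This paper gives a uniform bound for the rational points of bounded height which are unramified in a pro-$p$ cover of a variety over a number field. It follows that a variety has at most a power of $\log B$ integral points of height at most $B$ as soon as some finite \'etale cover of it has large pro-$p$ fundamental group. No local system is required. In particular the bound holds whenever the topological fundamental group has a large linear representation, over a field of any characteristic. For these varieties, this answers a question of Ellenberg, Lawrence and Venkatesh.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On an abelian variety over a number field, the number of rational points of height at most $B$ grows like a power of $\log B$, and the same is true of integral points on a torus. The proof has two halves: a descent along multiplication by $n$, and a comparison of the height of a point with the heights of its multiples. By the Chevalley--Weil theorem, the first half makes sense on any variety with many \'etale covers. The second half uses the group law, and without it much weaker bounds have been available.

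For example, Ellenberg, Lawrence and Venkatesh \cite{ELV} show that a variety carrying a geometric variation of Hodge structure whose period map has discrete fibres has $O_\epsilon(B^\epsilon)$ integral points of height at most $B$. Brunebarbe and Maculan \cite{BM} prove the same bound for normal varieties with large \'etale fundamental group, and Chiu \cite{chiu1} treats mixed period maps. The problem of replacing $B^\epsilon$ by a more precise bound is raised in \cite[\S 1.1]{ELV}. Recent work of Chiu \cite{chiu2} obtains coverings of polylogarithmic size from a tower of \'etale covers, assuming a comparison of heights on the twists of the tower and a polynomial bound for their number.

In this paper we recover the polylogarithmic bound from the pro-$p$ fundamental group alone. Let $X$ be a connected variety over an algebraically closed field of characteristic zero, and let $\pi_1^{(p)}(X)$ be the maximal pro-$p$ quotient of its \'etale fundamental group. Following Koll\'ar \cite{kollar}, we call this group \emph{large} if $\pi_1(Z^{\sm})$ has infinite image in it for every irreducible closed subvariety $Z\subset X$ of positive dimension. Let $K\subset\C$ be a number field, $S$ a finite set of finite places of $K$, and $H$ the absolute multiplicative height.

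\begin{theorem}\label{thm:main}
Let $X\subset\mathbb P^m_K$ be a geometrically connected quasi-projective variety, and let $\mathcal X$ be a model of $X$ over $\cO_{K,S}$. Suppose that, for some prime $p$, some connected finite \'etale cover of $X_{\Kbar}$ has large pro-$p$ fundamental group. Then there is a constant $C$ such that, for $B\geq 3$,
\[
\#\{x\in\mathcal X(\cO_{K,S}):H(x)\leq B\}=O\big((\log B)^C\big).
\]
\end{theorem}

When $X$ is projective, this counts all rational points. Linear representations give the most familiar source of examples.

\begin{corollary}\label{cor:linear}
Let $X\subset\mathbb P^m_K$ be a geometrically connected quasi-projective variety with model $\mathcal X$, let $F$ be any field, and let $\tau:\pi_1(X(\C))\to\GL_e(F)$ be any representation. Then there is a constant $C$ such that the points of $\mathcal X(\cO_{K,S})$ of height at most $B$ lie on $O((\log B)^C)$ irreducible subvarieties of $X_{\Kbar}$, on each of which $\tau$ has finite monodromy. In particular, if $\tau$ has infinite monodromy on every subvariety of positive dimension, then there are $O((\log B)^C)$ such points.
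\end{corollary}

The representation $\tau$ need not come from geometry or extend to the arithmetic fundamental group, and $F$ may have positive characteristic. We stress that Theorem \ref{thm:main} does not reach the full generality of \cite{BM}: we do not know how to treat an arbitrary large \'etale fundamental group (see Remark \ref{rem:limits}).

\subsection{Descent along pro-$p$ covers}
Let $X/K$ be a geometrically connected variety, $\Pi$ a pro-$p$ group, and
\[
\rho:\pi_1(X)\to\Pi
\]
a continuous homomorphism from the arithmetic fundamental group. A point $x\in X(K)$ gives a section $s_x:G_K\to\pi_1(X)$, well defined up to conjugation by $\pi_1(X_{\Kbar})$. Define $X(K)_{\rho,S}$ to be the set of $x$ for which $\rho\circ s_x$ is unramified at all finite places outside $S$. Put
\[
r:=\dim H^1(G_{K,S},\F_p),
\]
which is finite by the Hermite--Minkowski theorem. Theorem \ref{thm:main} is deduced from the following uniform statement, in which $h=\log H$.

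\begin{theorem}\label{thm:uniform}
Let $X\subset\A^N_K$ be a geometrically irreducible closed subvariety of dimension $n$, let $\rho$ be as above, and put $c:=2(n+2)^{2n}$. There is a constant $C$, depending only on $K$, $p$, $N$ and $\deg X$, with the following property. For every $t\geq1$, the set
\[
\{x\in X(K)_{\rho,S}:h(x)\leq t\}
\]
is contained in a union of at most $(Ct)^{c(r+4)}$ geometrically irreducible closed subvarieties of $X$, each of which has degree at most $(Ct)^c$ and finite monodromy under $\rho$.
\end{theorem}

The bound does not depend on $\rho$ or on the equations of $X$, and depends on $S$ only through $r$.

The idea of gaining from the degree of an \'etale cover is due to Ellenberg and Venkatesh \cite{EV}, and is developed in \cite{ELV} and \cite{BM}. There one fixes a cover and applies the determinant method \cite{BP}, \cite{HB}, \cite{broberg} to its twists. To obtain a power of $\log B$, the degree $M$ of the cover must grow with $B$. One must then control both the number of twists and the arithmetic complexity of each of them.

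The number of twists is controlled by cohomology modulo $p$. On any subvariety with infinite monodromy, and for any power $M$ of $p$, the points of interest lift to at most $M^r$ covers of degree exactly $M$ (section \ref{sec:descent}). As the covers are chosen after the subvariety, no quantitative form of largeness is needed.

The complexity of the covers is not controlled at all. Instead we construct an auxiliary function whose degree tends to infinity while the cover stays fixed. In the limit the cover enters only through the radii of convergence of Taylor series, and these lose only $O(\log M)$ in total (section \ref{sec:taylor}). The auxiliary function vanishes to high order at the points being counted, and a theorem of Waldschmidt and Skoda converts this into a hypersurface of small degree (section \ref{sec:aux}). This way of using multiplicities comes from Bombieri's work on algebraic values of meromorphic maps \cite{bombieri}.

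\subsection{Notation}
We write $G_K=\Gal(\Kbar|K)$, and $G_{K,S}$ for its maximal quotient unramified outside $S$ and the infinite places. A model of $X$ is a separated $\cO_{K,S}$-scheme of finite type with generic fibre $X$. Base points are suppressed. The \emph{monodromy} of a geometrically irreducible subvariety $Z$ is the image of $\pi_1(Z^{\sm}_{\Kbar})$. It is unchanged on replacing $Z^{\sm}$ by a dense open subset.

Put $\kappa=[K:\Q]$. For a place $v$ of $K$, the absolute value $|\cdot|_v$ extends a standard absolute value of $\Q$, the field $\C_v$ is the completion of an algebraic closure of $K_v$, and $n_v=[K_v:\Q_v]/\kappa$. If $v$ is finite, with uniformiser $\varpi$ and residue field of order $q$, then $n_v\log|\varpi|_v=-(\log q)/\kappa$. For $z\in K^N$ we put
\[
m_v(z)=\max(1,|z_1|_v,\dots,|z_N|_v),\qquad h(z)=\sum_v n_v\log m_v(z).
\]
The height $h(f)$ of a nonzero polynomial is the projective height of its vector of coefficients. We write $\|f\|_v$ for the maximum of the absolute values of the coefficients if $v$ is finite, and for their sum if $v$ is infinite.

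The degree of a closed subvariety of $\A^N$ is that of its projective closure. We use freely B\'ezout's inequality, and the fact that linear projections do not increase degrees. In sections \ref{sec:taylor} and \ref{sec:aux}, implied constants depend only on $K$, $p$ and $N$ unless we say otherwise.

\section{Counting twists}\label{sec:descent}

\begin{definition}
Let $U/K$ be a geometrically connected variety. A \emph{$p$-cover} of $U$ is a finite \'etale morphism $Y\to U$ over $K$ such that $Y_{\Kbar}\to U_{\Kbar}$ is a connected Galois cover of $p$-power degree.
\end{definition}

\begin{proposition}\label{prop:twists}
Let $U/K$ be geometrically connected, and let $\rho:\pi_1(U)\to\Pi$ be a continuous homomorphism to a pro-$p$ group such that $\rho(\pi_1(U_{\Kbar}))$ is infinite. Let $M$ be a power of $p$. Then there is a set of at most $M^r$ $p$-covers of $U$ of degree $M$, such that every point of $U(K)_{\rho,S}$ lifts to a $K$-point of one of them.
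\end{proposition}
\begin{proof}
We may assume that $\rho$ is surjective, so that $\Delta:=\rho(\pi_1(U_{\Kbar}))$ is normal in $\Pi$. Choose a finite quotient of $\Pi$ in which the image of $\Delta$ has order at least $M$. The chief factors of a finite $p$-group have order $p$. Hence $\Delta$ has an open subgroup $\Delta'$ of index exactly $M$ which is normal in $\Pi$.

Put $E=\Pi/\Delta'$ and $G=\Delta/\Delta'$, and let $\overline\rho:\pi_1(U)\to E$ be the induced map. The composite $\pi_1(U)\to E/G$ factors through a homomorphism $\varepsilon:G_K\to E/G$. For $z\in U(K)_{\rho,S}$, the homomorphism
\[
\sigma_z:=\overline\rho\circ s_z:G_K\to E
\]
lifts $\varepsilon$, and factors through the maximal pro-$p$ quotient of $G_{K,S}$. By the Burnside basis theorem this quotient has $r$ topological generators. The value of $\sigma_z$ on each generator lies in a prescribed coset of $G$. So at most $M^r$ homomorphisms $\sigma$ arise in this way.

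Given such a $\sigma$, let $\pi_1(U)$ act on the set $G$ by
\[
g\cdot a=\overline\rho(g)\,a\,\sigma(\overline g)^{-1},
\]
where $\overline g$ is the image of $g$ in $G_K$. The subgroup $\pi_1(U_{\Kbar})$ acts by left translation through its surjection onto $G$, so this action defines a $p$-cover $Y_\sigma\to U$ of degree $M$. If $\sigma_z=\sigma$, then $s_z(G_K)$ fixes the identity element of $G$. Hence $z$ lifts to $Y_\sigma(K)$.
\end{proof}

The next lemma is standard. It supplies the homomorphisms $\rho$ to which Proposition \ref{prop:twists} will be applied.

\begin{lemma}\label{lemma:unramified}
Let $W/K$ be a smooth geometrically connected quasi-projective variety with model $\mathcal W$. After replacing $K$ by a finite extension and enlarging $S$, there are a pro-$p$ group $\Pi$ and a continuous homomorphism $\rho:\pi_1(W)\to\Pi$ such that
\begin{enumerate}
\item $\rho$ induces an injection $\pi_1^{(p)}(W_{\Kbar})\to\Pi$;
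\item $\mathcal W(\cO_{K,S})\subset W(K)_{\rho,S}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By resolution of singularities and spreading out, we may assume that $\mathcal W$ is the complement of a relative normal crossings divisor in a smooth proper $\cO_{K,S}$-scheme. We may also assume that $p$ is invertible in $\cO_{K,S}$, and that there is a point $b\in\mathcal W(\cO_{K,S})$.

The group $\Delta=\pi_1^{(p)}(W_{\Kbar},b)$ is finitely generated, and $G_K$ acts on it through $s_b$. The automorphisms of $\Delta$ which are trivial on its Frattini quotient form an open pro-$p$ subgroup of $\Aut(\Delta)$ \cite[Proposition 5.5]{DDMS}. After extending $K$, the image $A$ of $G_K$ in $\Aut(\Delta)$ is therefore pro-$p$. Let $\rho$ be the map
\[
\pi_1(W)=\pi_1(W_{\Kbar})\rtimes G_K\longrightarrow\Pi:=\Delta\rtimes A .
\]
This satisfies (1).

For (2), let $I\subset G_K$ be an inertia group at a finite place outside $S$. Let $R$ be the corresponding strict henselisation, with fraction field $L=\Kbar^I$. By the specialisation theorem \cite[XIII, 2.9 and 2.10]{SGA1}, the natural map $\Delta\to\pi_1^{(p)}(\mathcal W_R)$ is an isomorphism. Hence the quotient $\Delta\rtimes I$ of $\pi_1(W_L)$ retracts onto $\Delta$. The kernel $I'$ of the retraction is a normal complement to $\Delta$, so it centralises $\Delta$.

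Since $\Spec R$ is simply connected, $s_x(I)$ maps onto $I'$ for every $x\in\mathcal W(R)$. Taking $x=b$ shows that $I'$ is the factor $I$ of $\Delta\rtimes I$, and that $I$ acts trivially on $\Delta$. Thus $I'$ has trivial image in $\Pi$, which proves (2).
\end{proof}

\section{Taylor expansions on $p$-covers}\label{sec:taylor}

In this section and the next, $Z\subset\A^N_K$ is an irreducible closed subvariety of dimension $d\geq1$ and degree at most $\delta$, and $t\geq1$ is a real number. A \emph{cut} of $Z$ is a polynomial over $K$ which does not vanish identically on $Z$. We say that a set is covered by some cuts if it lies in the union of their zero sets.

\subsection{Equations of small height}
After renumbering the coordinates, we may assume that $x=(x_1,\dots,x_d)$ is a transcendence basis of $K(Z)$. Then $[K(Z):K(x)]\leq\delta$. For $d<i\leq N$, let $f_i\in K[x,x_i]$ be an irreducible polynomial vanishing on $Z$. It has degree at most $\delta$, and $\partial_if_i:=\partial f_i/\partial x_i$ is a cut of $Z$. Define
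\[
U:=\{z\in Z:\partial_if_i(z)\neq0\text{ for all }i>d\}.
\]
The scheme given by $f_i=0$ and $\partial_if_i\neq0$, for all $i>d$, is \'etale over $\A^d$, and $U$ is one of its connected components. Hence $U$ is smooth and affine, and $x:U\to\A^d$ is \'etale. In particular, if $U(K)$ is nonempty then $Z$ is geometrically irreducible.

The following argument is due to Heath-Brown \cite[Theorem 4]{HB}.

\begin{lemma}\label{lemma:HB}
Either the points of $Z(K)$ of height $h\leq t$ are covered by one cut of degree at most $\delta$, or
\begin{equation}\label{eqn:small}
h(f_i)\ll\delta^{d+2}t\qquad\text{for all }i>d.
\end{equation}
\end{lemma}
\begin{proof}
Fix $i$. The polynomials in $x,x_i$ of degree at most $\deg f_i$ form a space of dimension $L\leq(\delta+1)^{d+1}$. Consider the subspace of those which vanish at all the points in question. An element of it which is not proportional to $f_i$ is not divisible by $f_i$, and hence is a cut.

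If there is no such element, then the coefficient vector of $f_i$ is proportional to the vector of maximal minors of an $(L-1)\times L$ matrix. Each row of this matrix lists the values of the monomials at one of the points. Hence $h(f_i)\leq L(\delta t+\log L)$.
\end{proof}

For the rest of this section and the next we assume \eqref{eqn:small}. Let $z\in U(K)$ have $h(z)\leq t$. For $i>d$, and variables $u=(u_1,\dots,u_d)$ and $w$, put
\[
g_i(u,w):=\frac{f_i(x(z)+u,\,z_i+w)}{\partial_if_i(z)},\qquad \gamma_v(z):=\max\big(1,\max_{i>d}\|g_i\|_v\big).
\]
The constant term of $g_i$ is $0$ and its coefficient of $w$ is $1$, so $\|g_i\|_v\geq1$ for all $v$. Expanding $f_i$ and applying the product formula to $\partial_if_i(z)$ gives
\[
\sum_vn_v\log\|g_i\|_v\leq h(f_i)+\delta(t+\log2)+(d+1)\log(\delta+1).
\]
Hence there is a constant $C_0\geq1$, depending only on $N$, such that
\begin{equation}\label{eqn:Lambda}
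\sum_vn_v\log\gamma_v(z)\leq\Lambda:=C_0\,\delta^{d+2}t .
\end{equation}

\subsection{Radii of convergence}
Let $Y\to U$ be finite \'etale, and let $y\in Y(K)$ lie above $z$. Then $u=x-x(z)$ is a system of local parameters at $y$. For $\theta\in K[Y]$ we write $\theta_y\in K[[u]]$ for the Taylor series of $\theta$ at $y$. We first treat the case $Y=U$, which is a form of Eisenstein's theorem.

\begin{lemma}\label{lemma:implicit}
Let $\theta\in K[U]$, and write $\gamma=\gamma_v(z)$. Then $\theta_z$ converges on the open polydisc in $\C_v^d$ of radius $\gamma^{-2}$ if $v$ is finite, and of radius $\gamma^{-2}/16$ if $v$ is infinite.
\end{lemma}
\begin{proof}
The ring $K[U]$ is generated by the coordinates and the inverses of the $\partial_if_i$. So it is enough to show that the formal solution $w=\psi(u)$ of $g_i(u,w)=0$ with $\psi(0)=0$ converges on the polydisc, and that so does the inverse of $(\partial g_i/\partial w)(u,\psi(u))$. Write $g_i=w-e(u,w)$. Every monomial $u^\alpha w^j$ of $e$ satisfies $2|\alpha|+j\geq2$.

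Suppose $v$ is finite. Choose $a\in K$ with $|a|_v=\gamma$, and substitute $u=u'/a^2$ and $w=w'/a$. The equation becomes $w'=e'(u',w')$, where $e'$ has $v$-integral coefficients and has neither a constant term nor a term in $w'$ alone of degree one. Its solution is a $v$-integral power series in $u'$ without constant term. Along this solution, $\partial g_i/\partial w=1-\partial e'/\partial w'$ is a $v$-integral power series in $u'$ with constant term $1$, and hence so is its inverse. All these series converge for $|u'_j|_v<1$.

Suppose $v$ is infinite. If $|u_j|<1/(16\gamma^2)$ for all $j$ and $|w|=1/(4\gamma)$, then $|e(u,w)|\leq1/(16\gamma)<|w|$. By Rouch\'e's theorem, $g_i(u,\cdot)$ has exactly one zero in the disc $|w|<1/(4\gamma)$, and this zero is simple. It therefore depends holomorphically on $u$, and $\partial g_i/\partial w$ does not vanish there.
\end{proof}

For $v$ finite and $R\in|\C_v^\times|$, let $T_R$ be the Tate algebra of the closed polydisc of radius $R$ over $\C_v$, with Gauss norm $|\cdot|_R$. The next lemma is an elementary relative of a theorem of Dwork and Robba \cite{DR}.

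\begin{lemma}\label{lemma:split}
Let $G$ be a group of order $M$, a power of $p$. Then every $G$-torsor over $\Spec T_R$ becomes trivial over $T_{R'}$, where $R'=|M|_v^2R$.
\end{lemma}
\begin{proof}
We use induction on $M$. If $M>1$, let $G'\subset G$ be a normal subgroup of index $p$, and consider the induced $G/G'$-torsor. The ring $T_R$ is factorial \cite[Theorem 5.2.6/1]{BGR}, so by Kummer theory this torsor is obtained by extracting a $p$th root of a unit. Every unit is a constant multiple of $1+\eta$, with $\eta(0)=0$ and $|\eta|_R<1$ \cite[Proposition 5.1.3/1]{BGR}.

Put $R_1=|p|_v^2R$. Since $\eta(0)=0$, we have $|\eta|_{R_1}<|p|_v^2$. On the other hand
\[
\left|\binom{1/p}{j}\right|_v\leq|p|_v^{-2j}\qquad(j\geq0).
\]
Hence the binomial series for $(1+\eta)^{1/p}$ converges in $T_{R_1}$, and the $G/G'$-torsor is trivial over $T_{R_1}$. Over $T_{R_1}$ the original torsor is thus induced from a $G'$-torsor, to which the inductive hypothesis applies.
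\end{proof}

\begin{proposition}\label{prop:radii}
Let $Y\to U$ be a $p$-cover of degree $M$, and let $y\in Y(K)$ lie above a point $z$ with $h(z)\leq t$. Define
\[
R_v:=\begin{cases}\gamma_v(z)^{-2}\,|M|_v^2&v\text{ finite},\\ \gamma_v(z)^{-2}/16&v\text{ infinite}.\end{cases}
\]
Then, for every $\theta\in K[Y]$ and every $v$, the series $\theta_y$ converges on the open polydisc of radius $R_v$ in $\C_v^d$. Moreover $R_v\leq1$, and
\begin{equation}\label{eqn:radii}
\sum_vn_v\log(1/R_v)\leq2\Lambda+2\log M+\log16 .
\end{equation}
\end{proposition}
\begin{proof}
The inequality follows from \eqref{eqn:Lambda}. If $v$ is infinite, Lemma \ref{lemma:implicit} gives a holomorphic map from the polydisc to $U(\C)$. Since the polydisc is simply connected, this lifts to a map to $Y(\C)$ sending $0$ to $y$.

If $v$ is finite, take any $R<\gamma_v(z)^{-2}$ in $|\C_v^\times|$. Lemma \ref{lemma:implicit} gives a morphism $\Spec T_R\to U_{\C_v}$. By Lemma \ref{lemma:split}, its restriction to $\Spec T_{|M|_v^2R}$ lifts to a morphism to $Y_{\C_v}$ sending $0$ to $y$.

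In both cases, uniqueness of formal lifts along an \'etale morphism shows that the pullback of $\theta$ has Taylor series $\theta_y$.
\end{proof}

\section{The auxiliary function}\label{sec:aux}

For a finite set $\Sigma\subset\C^d$, let $\omega_k(\Sigma)$ be the least degree of a nonzero polynomial which vanishes to order at least $k$ at every point of $\Sigma$.

\begin{theorem}[Waldschmidt \cite{waldschmidt}, Skoda \cite{skoda}]\label{thm:WS}
For all $k\geq1$, we have $\omega_1(\Sigma)\leq d\,\omega_k(\Sigma)/k$.
\end{theorem}

We need this only for large $k$ divisible by $d$. In that case it also follows from \cite[Theorem A]{ELS}, applied to the homogeneous ideal of $\Sigma$. If $\Sigma\subset K^d$, then by linear algebra a polynomial of degree $\omega_1(\Sigma)$ vanishing on $\Sigma$ can be found over $K$.

We keep the notation of section \ref{sec:taylor}, and suppose that $Z$ is geometrically irreducible.

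\begin{proposition}\label{prop:cuts}
There is a power $M$ of $p$, with $M\ll\Lambda^{d+1}$, which has the following property. For every $p$-cover $Y\to U$ of degree $M$, the points $z\in U(K)$ which have $h(z)\leq t$ and lift to $Y(K)$ are covered by $O(\Lambda^{2d+1}M\delta)$ cuts of degree at most $d^2M\delta$.
\end{proposition}

The rest of this section is devoted to the proof. Let $A=\lceil C_1\Lambda\rceil$, and let $M$ be the least power of $p$ with
\begin{equation}\label{eqn:M}
M\geq A^{d+1}.
\end{equation}
We have $\log M\leq\log p+(d+1)\log A$ and $1\leq t\leq\Lambda$. We may therefore choose $C_1$, depending only on $K$, $p$ and $N$, so that
\begin{equation}\label{eqn:A}
\frac{(A-1-\kappa)\log2}{\kappa}>2\Lambda+2\log M+\log16+d(t+\log2).
\end{equation}
Fix a $p$-cover $Y\to U$ of degree $M$, and put
\[
D:=[K(Y):K(x)],\qquad\text{so that}\qquad M\leq D\leq M\delta .
\]
Let $\Sigma\subset Y(K)$ be the finite set of points lying above points of height $h\leq t$.

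\subsection{Partition into sheets}
Let $y\in\Sigma$ lie above $z$. Call a finite place $v\nmid p$ \emph{good} for $y$ if $\gamma_v(z)=m_v(z)=1$. Any other finite place not dividing $p$ contributes at least $(\log2)/\kappa$ to the sum in \eqref{eqn:Lambda} or to $h(z)$, so there are $O(\Lambda)$ of these. By the prime ideal theorem, we can choose a set of $O(\Lambda)$ places, all of norm $O(\Lambda^2)$, which contains a good place for each $y\in\Sigma$.

Let $v_0$ be one of these places, with norm $q$ and uniformiser $\varpi$, and suppose that it is good for $y$. Then $R_{v_0}=1$ in Proposition \ref{prop:radii}. Let $\mathbb D\subset\C_{v_0}^d$ be the open unit polydisc containing $x(y)$. There are at most $q^d$ possibilities for $\mathbb D$. Taylor expansion at $y$ defines an injective homomorphism of $K[x]$-algebras
\[
\iota_y:K[Y]\to\cO(\mathbb D),\qquad\theta\mapsto\theta_y(x-x(y)).
\]
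This extends to an embedding of $K(Y)$, over $K(x)$, into the fraction field of the domain $\cO(\mathbb D)$. For given $\mathbb D$, there are thus at most $D$ possibilities for $\iota_y$.

Hence $\Sigma$ is a union of $O(\Lambda\cdot\Lambda^{2d}\cdot M\delta)$ subsets, on each of which $v_0$, $\mathbb D$ and $\iota_y$ are constant. Let $\Sigma'$ be one of them, and fix $y_0\in\Sigma'$. For all $y\in\Sigma'$ and $\theta\in K[Y]$ we have
\begin{equation}\label{eqn:shift}
\theta_y(u)=\theta_{y_0}(u+a_y),\qquad a_y:=x(y)-x(y_0)\in\varpi\cO_{v_0}^d .
\end{equation}
It is enough to show that $\omega_1(x(\Sigma'))\leq d^2D$, because a nonzero polynomial in $x$ is a cut of $Z$.

\subsection{Construction}
Choose $\theta_1,\dots,\theta_M\in K(Y)$ which are linearly independent over $K(x)$. After multiplying them by a suitable polynomial, we may assume that they are integral over $\cO_K[x]$. Since $Y$ is normal, they lie in $K[Y]$.

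For $y\in\Sigma'$, the series $(\theta_i)_y$ satisfies the same monic equation as $\theta_i$. Hence on the open polydisc of radius $R_v$ it is bounded by a constant $\tau_v=\tau_v(y)\geq1$. We may take $\tau_v=1$ whenever $v$ is finite and $x(y)$ is $v$-integral. In particular $\tau_v=1$ for almost all $v$, and $(\theta_i)_{y_0}\in\cO_{v_0}[[u]]$. We have no control over the remaining $\tau_v$, but they do not depend on the parameter $k$ which we now introduce.

Let $k$ be a large integer. We consider functions
\[
s=\sum_{i=1}^MP_i(x)\,\theta_i,
\]
where the $P_i\in\Z[x]$ have degree less than $k$ in each variable. Such a function has $Mk^d$ coefficients, and $s_{y_0}\in\cO_{v_0}[[u]]$.

\begin{lemma}\label{lemma:siegel}
There is a nonzero $s$ as above, with coefficients of absolute value at most $q^k$, such that all coefficients of $s_{y_0}$ in degree less than $Ak$ are divisible by $\varpi^{Ak}$.
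\end{lemma}
\begin{proof}
There are at most $(Ak)^d$ monomials of degree less than $Ak$. So the relevant coefficients of $s_{y_0}$ take at most $q^{(Ak)^{d+1}}$ values modulo $\varpi^{Ak}$. The number of choices of the $P_i$ with coefficients in $\{0,\dots,q^k\}$ exceeds $q^{Mk^{d+1}}$. By \eqref{eqn:M}, two choices give the same values. Their difference is nonzero by the linear independence of the $\theta_i$.
\end{proof}

\subsection{Extrapolation}

\begin{lemma}\label{lemma:vanishing}
If $k$ is sufficiently large, the function $s$ of Lemma \ref{lemma:siegel} vanishes to order at least $k$ at every point of $\Sigma'$.
\end{lemma}
\begin{proof}
Let $y\in\Sigma'$ lie above $z$, and suppose that the coefficient $b\in K$ of $u^\alpha$ in $s_y$ is nonzero, where $|\alpha|<k$. We estimate $b$ at every place.

Write $s_{y_0}=\sum b_\beta u^\beta$. By \eqref{eqn:shift},
\[
b=\sum_{\beta\geq\alpha}\binom{\beta}{\alpha}b_\beta\,a_y^{\beta-\alpha}\qquad\text{in }K_{v_0}.
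\]
The terms with $|\beta|<Ak$ are divisible by $\varpi^{Ak}$, and the others by $\varpi^{Ak-|\alpha|}$. Hence
\[
n_{v_0}\log|b|_{v_0}\leq-\frac{(A-1)k\log q}{\kappa}.
\]

At the other places we apply Cauchy's inequality on the polydisc of Proposition \ref{prop:radii}. On this polydisc, the coordinates of $x(y)+u$ are bounded by $m_v(z)$ if $v$ is finite, and by $2m_v(z)$ if $v$ is infinite. This gives
\[
|b|_v\leq\begin{cases}R_v^{-k}\,m_v(z)^{dk}\,\tau_v&v\text{ finite},\\ R_v^{-k}\,(2m_v(z))^{dk}\,q^k\,Mk^d\,\tau_v&v\text{ infinite}.\end{cases}
\]
We insert these estimates in the product formula, use \eqref{eqn:radii}, and divide by $k$. The result is
\[
\frac{(A-1-\kappa)\log q}{\kappa}\leq2\Lambda+2\log M+\log16+d(t+\log2)+\frac{\log(Mk^d)+\sum_vn_v\log\tau_v}{k}.
\]
The last term tends to $0$ as $k\to\infty$. Since $q\geq2$, this contradicts \eqref{eqn:A} for large $k$. As $\Sigma'$ is finite, the lemma follows.
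\end{proof}

Now let $\Phi$ be the norm of $s$ from $K(Y)$ to $K(x)$. It is nonzero, and it is a polynomial because $s$ is integral over $K[x]$. The quotient $\Phi/s$ is a product of conjugates of $s$, so it is also integral over $K[x]$, and hence regular on $Y$. Since $x:Y\to\A^d$ is \'etale, Lemma \ref{lemma:vanishing} shows that $\Phi$ vanishes to order at least $k$ at every point of $x(\Sigma')$.

Let $\Theta_i$ be the $D\times D$ matrix of multiplication by $\theta_i$ in a fixed basis of $K(Y)$ over $K(x)$. Then $\Phi=\det(\sum_iP_i\Theta_i)$, so $\deg\Phi\leq Ddk+C_2$ for some $C_2$ independent of $k$. By Theorem \ref{thm:WS},
\[
\omega_1(x(\Sigma'))\leq d^2D+dC_2/k .
\]
Letting $k\to\infty$ completes the proof of Proposition \ref{prop:cuts}. \qed

\section{Proofs of the main results}

\subsection{Induction on the dimension}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Let $\Omega$ be the set of points of $X(K)_{\rho,S}$ with $h\leq t$. Implied constants in this proof depend only on $K$, $p$, $N$ and $\deg X$. Call an irreducible closed subvariety of $X$ \emph{terminal} if it is geometrically irreducible and has finite monodromy. A rational point is terminal.

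Let $Z\subset X$ be an irreducible closed subvariety of dimension $d$ and degree at most $\delta$, which meets $\Omega$ and is not terminal. Then $d\geq1$. With $\Lambda$ as in \eqref{eqn:Lambda}, we claim that there is a number $M$, with $1\leq M\ll\Lambda^{d+1}$, such that $\Omega\cap Z$ is covered by
\begin{equation}\label{eqn:step}
O(M^r\cdot\Lambda^{2d+1}M\delta)\ \text{ cuts of $Z$, of degree }\ O(M\delta).
\end{equation}

This is clear in the first case of Lemma \ref{lemma:HB}, so assume \eqref{eqn:small}. The points outside $U$ are covered by the cuts $\partial_if_i$, so we may assume that $U(K)$ is nonempty. Then $Z$ is geometrically irreducible, and since it is not terminal, $\rho(\pi_1(U_{\Kbar}))$ is infinite. Take $M$ from Proposition \ref{prop:cuts}. By Proposition \ref{prop:twists}, the points of $\Omega\cap U$ lift to at most $M^r$ $p$-covers of $U$ of degree $M$. Applying Proposition \ref{prop:cuts} to each of them proves the claim.

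By B\'ezout's inequality, each of these cuts meets $Z$ in $O(M\delta^2)$ irreducible components, of dimension $d-1$ and degree $O(M\delta^2)$. Put $e_j=(n+2)^{2j}-1$, and suppose that $\delta\ll t^{e_j}$. Since
\[
(n+1)\big((n+2)e_j+1\big)+2e_j\leq e_{j+1},
\]
we have $\Lambda^{d+1}\delta^2\ll t^{e_{j+1}}$. Thus $M$, $M\delta$ and $M\delta^2$ are all $O(t^{e_{j+1}})$, and $\Lambda^{2d+1}\ll t^{2e_{j+1}}$. By \eqref{eqn:step}, for a suitable constant $C$, the set $\Omega\cap Z$ lies on at most $(Ct)^{(r+4)e_{j+1}}$ irreducible subvarieties of dimension $d-1$ and degree at most $(Ct)^{e_{j+1}}$.

We start from $X$, whose degree is $O(t^{e_0})$. At each stage we discard the subvarieties which do not meet $\Omega$, keep the terminal ones, and apply the above to the rest. After at most $n$ stages only terminal subvarieties remain. The theorem follows, because $e_1+\dots+e_n\leq2(n+2)^{2n}$.
\end{proof}

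\subsection{Integral points}
Theorem \ref{thm:main} is a special case of the following proposition, since its hypothesis says that the subvarieties appearing below are points.

\begin{proposition}\label{prop:cover}
Let $X\subset\mathbb P^m_K$ be a geometrically connected quasi-projective variety with model $\mathcal X$. Let $\phi:X'\to X_{\Kbar}$ be a connected finite \'etale cover, and put $\Sigma=\phi^{-1}(\mathcal X(\cO_{K,S}))$. Then there is a constant $C$ such that, for $t\geq1$, the points $y\in\Sigma$ with $h(\phi(y))\leq t$ lie on $O(t^C)$ irreducible closed subvarieties of $X'$, each having finite monodromy in $\pi_1^{(p)}(X')$.
\end{proposition}
\begin{proof}
We keep the set $\Sigma$ fixed, and enlarge $K$ and $S$ as needed. The cover $\phi$ spreads out to a finite \'etale cover $\mathcal X'\to\mathcal X$. By the Chevalley--Weil and Hermite--Minkowski theorems, we may assume that $\Sigma\subset\mathcal X'(\cO_{K,S})$.

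We prove the assertion for $\Sigma\cap W$, for every closed subvariety $W\subset X'$, by Noetherian induction. We may assume that $W$ is geometrically irreducible, of positive dimension, and defined over $K$. It is enough to treat the points in a dense open subset of $W$.

Choose a projective resolution $\widetilde W\to W$, and a dense affine open subset $V\subset W$ over which it is an isomorphism. Embed $V$ as a closed subvariety of some $\A^N$. Since $\phi$ is finite, the coordinates on $V$ are algebraic over the function field of $\phi(W)$. Hence on a dense open subset of $V$ we have
\[
h(y)=O\big(h(\phi(y))+1\big).
\]

After enlarging $S$, the map $\widetilde W\to X'$ extends to a proper morphism of models. By the valuative criterion, the points of $\Sigma\cap V$ are integral points of the model of $\widetilde W$. Apply Lemma \ref{lemma:unramified} to $\widetilde W$, and restrict the resulting homomorphism $\rho$ to $\pi_1(V)$. Then $\Sigma\cap V\subset V(K)_{\rho,S}$.

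By Theorem \ref{thm:uniform}, the points in question lie on $O(t^C)$ geometrically irreducible subvarieties of $V$ with finite monodromy under $\rho$. By Lemma \ref{lemma:unramified}(1), these have finite monodromy in $\pi_1^{(p)}(\widetilde W_{\Kbar})$, and hence in $\pi_1^{(p)}(X')$. Their closures in $X'$ are the required subvarieties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:linear}]
The image $\Gamma$ of $\tau$ is finitely generated, so it lies in $\GL_e(R)$ for some finitely generated subring $R\subset F$. Let $\mathfrak m$ be a maximal ideal of $R$, and let $p$ be the characteristic of the finite field $R/\mathfrak m$. Let $\Gamma_j$ be the kernel of $\Gamma\to\GL_e(R/\mathfrak m^j)$. The quotients $\Gamma_1/\Gamma_j$ are finite $p$-groups, and $\bigcap_j\Gamma_j=1$ by Krull's intersection theorem.

By the Riemann existence theorem, $\Gamma_1$ defines a connected finite \'etale cover $X'$ of $X_{\C}$. The \'etale fundamental group is invariant under extension of algebraically closed fields of characteristic zero, so $X'$ is defined over $\Kbar$. The pullback of $\tau$ induces a homomorphism
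\[
\pi_1^{(p)}(X')\to\varprojlim_j\Gamma_1/\Gamma_j ,
\]
whose target contains $\Gamma_1$. Hence if $Z'\subset X'$ has finite monodromy in $\pi_1^{(p)}(X')$, then $\tau$ has finite monodromy on $Z'$. The same then holds on the image of $Z'$ in $X_{\Kbar}$, of which $Z'$ is generically a finite \'etale cover. Now apply Proposition \ref{prop:cover}.
\end{proof}

\section{Examples}

\subsection{Abelian varieties and tori}
An abelian variety has large pro-$p$ fundamental group for every $p$. If its Mordell--Weil rank is $s$, then its number of rational points of height at most $B$ has order $(\log B)^{s/2}$. So the shape of the bound in Theorem \ref{thm:main} cannot be improved.

The linear dependence of the exponent on $r$ in Theorem \ref{thm:uniform} is also necessary. Suppose that $\mu_p\subset K$ and that $S$ contains the places above $p$. Let $X=\mathbb G_m$, embedded in $\A^2$ as a hyperbola, and let
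\[
\rho:\pi_1(X)\to\Z_p(1)\rtimes\Gal(K(\mu_{p^\infty})|K)
\]
be given by the Kummer tower. Then $X(K)_{\rho,S}=\cO_{K,S}^\times$. If this group has rank $s$, the number of its points with $h\leq t$ has order $t^s$, while Kummer theory gives
\[
r=s+1+\dim\Cl(\cO_{K,S})[p].
\]
We have made no attempt to optimise the dependence on $n$.

\subsection{Period maps}
Suppose that $X_{\C}$ is smooth and carries a polarisable variation of Hodge structure. By the theorem of the fixed part, a subvariety with finite monodromy lies in a fibre of the period map. Corollary \ref{cor:linear} therefore shows that the integral points of height at most $B$ lie in $O((\log B)^C)$ fibres. In particular, the bound $O_\epsilon(B^\epsilon)$ of \cite[Theorem 1.1]{ELV} may be replaced by a power of $\log B$, and the variation need not be geometric.

\subsection{Residually $p$ fundamental groups}
Suppose that $\pi_1(X(\C))$ has a subgroup of finite index which is residually a finite $p$-group, and that every subvariety of positive dimension has infinite monodromy in $\pi_1(X(\C))$. The argument used for Corollary \ref{cor:linear} shows that the corresponding cover has large pro-$p$ fundamental group. So Theorem \ref{thm:main} applies, whether or not $\pi_1(X(\C))$ is linear.

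\begin{remark}\label{rem:limits}
Proposition \ref{prop:twists} uses the pro-$p$ hypothesis twice. It provides covers of every $p$-power degree, and it allows $G_{K,S}$ to be replaced by a finitely generated quotient. For a general large \'etale fundamental group, we can neither exclude long gaps between the degrees of the available covers nor bound the number of their twists polynomially. In that generality we do not improve on \cite{BM}. Nor do our results give the finiteness statements which the Lang--Vojta conjecture predicts in the hyperbolic case.
\end{remark}

\begin{thebibliography}{DdSMS99}

\bibitem[BGR84]{BGR}
S.~Bosch, U.~G\"untzer, and R.~Remmert.
\newblock {\em Non-Archimedean analysis}, volume 261 of {\em Grundlehren der mathematischen Wissenschaften}.
\newblock Springer, 1984.

\bibitem[BM24]{BM}
Y.~Brunebarbe and M.~Maculan.
\newblock Counting integral points of bounded height on varieties with large fundamental group.
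\newblock {\em J. Reine Angew. Math.}, 807:31--53, 2024.

\bibitem[Bom70]{bombieri}
E.~Bombieri.
\newblock Algebraic values of meromorphic maps.
\newblock {\em Invent. Math.}, 10:267--287, 1970.

\bibitem[BP89]{BP}
E.~Bombieri and J.~Pila.
\newblock The number of integral points on arcs and ovals.
\newblock {\em Duke Math. J.}, 59(2):337--357, 1989.

\bibitem[Bro04]{broberg}
N.~Broberg.
\newblock A note on a paper by R.~Heath-Brown: ``The density of rational points on curves and surfaces''.
\newblock {\em J. Reine Angew. Math.}, 571:159--178, 2004.

\bibitem[Chi22]{chiu1}
K.~C.~T. Chiu.
\newblock Arithmetic sparsity in mixed Hodge settings.
\newblock {\em arXiv:2206.11195}, 2022.

\bibitem[Chi26]{chiu2}
K.~C.~T. Chiu.
\newblock Tower of coverings and polylog-size coverings of rational points.
\newblock {\em arXiv:2610.06166}, 2026.

\bibitem[DdSMS99]{DDMS}
J.~D. Dixon, M.~P.~F. du~Sautoy, A.~Mann, and D.~Segal.
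\newblock {\em Analytic pro-$p$ groups}.
\newblock Cambridge University Press, second edition, 1999.

\bibitem[DR79]{DR}
B.~Dwork and P.~Robba.
\newblock On natural radii of $p$-adic convergence.
\newblock {\em Trans. Amer. Math. Soc.}, 256:199--213, 1979.

\bibitem[ELS01]{ELS}
L.~Ein, R.~Lazarsfeld, and K.~E. Smith.
\newblock Uniform bounds and symbolic powers on smooth varieties.
\newblock {\em Invent. Math.}, 144(2):241--252, 2001.

\bibitem[ELV23]{ELV}
J.~S. Ellenberg, B.~Lawrence, and A.~Venkatesh.
\newblock Sparsity of integral points on moduli spaces of varieties.
\newblock {\em Int. Math. Res. Not. IMRN}, (17):15073--15101, 2023.

\bibitem[EV05]{EV}
J.~Ellenberg and A.~Venkatesh.
\newblock On uniform bounds for rational points on nonrational curves.
\newblock {\em Int. Math. Res. Not.}, (35):2163--2181, 2005.

\bibitem[HB02]{HB}
D.~R. Heath-Brown.
\newblock The density of rational points on curves and surfaces.
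\newblock {\em Ann. of Math. (2)}, 155(2):553--598, 2002.

\bibitem[Kol95]{kollar}
J.~Koll\'ar.
\newblock {\em Shafarevich maps and automorphic forms}.
\newblock Princeton University Press, 1995.

\bibitem[SGA1]{SGA1}
A.~Grothendieck and M.~Raynaud.
\newblock {\em Rev\^etements \'etales et groupe fondamental}, volume 224 of {\em Lecture Notes in Mathematics}.
\newblock Springer, 1971.

\bibitem[Sko77]{skoda}
H.~Skoda.
\newblock Estimations $L^2$ pour l'op\'erateur $\overline\partial$ et applications arithm\'etiques.
\newblock In {\em S\'eminaire Pierre Lelong (Analyse), 1975/76}, volume 578 of {\em Lecture Notes in Mathematics}, pages 314--323. Springer, 1977.

\bibitem[Wal77]{waldschmidt}
M.~Waldschmidt.
\newblock Propri\'et\'es arithm\'etiques de fonctions de plusieurs variables II.
\newblock In {\em S\'eminaire Pierre Lelong (Analyse), 1975/76}, volume 578 of {\em Lecture Notes in Mathematics}, pages 108--135. Springer, 1977.

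\end{thebibliography}

\end{document}
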